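\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cut}{\mathsf C}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\rt}{\varnothing}
\newcommand{\pt}{p_{\mathrm T}}
\newcommand{\qt}{q_{\mathrm T}}
\newcommand{\ct}{c_{\mathrm T}}
\newcommand{\yt}{y_{\mathrm T}}

\title[Bootstrap percolation on nonamenable graphs]
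{Hybrid transition and metastability for bootstrap percolation
on highly nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bootstrap percolation on a vertex-transitive graph of degree $d$ with
threshold $\theta=d-k+1$, where $k\ge3$ is fixed. On a regular tree this process
has a hybrid transition at an initial density $\pt$ and is metastable just above
it. We prove that this picture holds on every transitive graph whose spectral
radius is below a constant depending only on $k$, whatever its cycles. The
terminal density jumps at $\pt$, and at $\pt-h$ it lies about $A\sqrt h$ below its
critical value. At $\pt$ it is approached at speed $B/t$. At $\pt+h$ the whole jump
is traversed at time $(\pi B/A)h^{-1/2}+O(1)$. The result covers hyperbolic
lattices of large degree and suitable Cayley graphs of every finitely generated
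nonamenable group.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $\G$ be an infinite graph of constant degree $d$ and let $\theta\ge1$ be an
integer. Bootstrap percolation on $\G$ starts from a configuration in which each
vertex is independently occupied with probability $p$ and vacant otherwise. A
vacant vertex with at least $\theta$ occupied neighbors turns occupied at rate one,
and no vertex ever turns vacant. If $k:=d-\theta+1$, the vertices that stay vacant
at all times form the $k$-core of the initially vacant set, i.e., its largest
subset in which every vertex has at least $k$ neighbors.

Chalupa, Leath and Reich~\cite{CLR} found that on a regular tree with $3\le k<d$
the terminal density has a \emph{hybrid} singularity at some $\pt\in(0,1)$. It
jumps, as at a first-order transition, and yet it approaches the jump with a
square-root law, as at a critical point (see also Balogh, Peres and
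Pete~\cite{BPP} and Fontes and Schonmann~\cite{FS}). Biskup and
Schonmann~\cite{BS} identified the dynamical counterpart: for $p=\pt+h$, the density
stays near its critical value for a time $\alpha h^{-1/2}$ and then rises to one
within a time of order unity. Related results are available for Galton--Watson
trees (Shapira~\cite{Sh}) and sparse random graphs (Pittel, Spencer and
Wormald~\cite{PSW}, Balogh and Pittel~\cite{BP}, Iwata and Sasa~\cite{IS}). In
these settings cycles are absent or disappear in the limit, and the density obeys a
closed equation.

Whether the hybrid transition survives the presence of cycles has long been
debated, partly because it serves as a model of jamming (Schwarz, Liu and
Chayes~\cite{SLC}). On hypercubic lattices the threshold for full occupancy is zero
or one (Schonmann~\cite{S92}). For the infinite $k$-core in high dimensions, an
expansion of Harris and Schwarz~\cite{HS} suggested that the hybrid transition
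persists, while Rizzo~\cite{R} argued that loop corrections destroy it. Sausset,
Toninelli, Biroli and Tarjus~\cite{STBT} gave heuristic and numerical evidence that
hyperbolic lattices behave as trees do. Simulations by Lopez and
Schwarz~\cite{LS} on some lattices of low degree pointed instead to a continuous
transition. For ordinary percolation and the Ising model, a small spectral radius
is known to force mean-field behavior (Schonmann~\cite{S01}). The correlation
inequalities behind that result have no evident analogue here, because two
avalanches that meet may reinforce each other.

We show that, for fixed $k\ge3$, a small spectral radius forces the hybrid
transition together with its metastability. No assumption is made on girth,
planarity or unimodularity. Theorem~\ref{thm} gives the jump, a square-root law
with amplitude $A$, critical relaxation $B/t$, and a collapse of the metastable
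state at time
\begin{equation}
\alpha h^{-1/2}+O(1),\qquad\text{where }\alpha=\pi B/A.
\end{equation}
As far as we know, neither the square-root law nor the metastable time scale had
been established on a transitive graph with cycles on all scales.

Comparison with a tree does not suffice. Cycles shift $\pt$ by a fixed amount,
whereas the bottleneck through which the system passes has width of order $h$. We
therefore show that the total effect of the cycles is a smooth functional of the
recent history of one density, uniformly through the transition. The tool is an
expansion of a branching random walk according to the first edge not spanned by a
self-contact. This idea comes from the lace expansion (Brydges and
Spencer~\cite{BrS}, Hara and Slade~\cite{HaS}). We apply it only to derivatives of
bounded order, so that no bound on the critical response is needed in advance. The
resulting bottleneck integral is the one evaluated in~\cite{BS}.

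\section{Recursion equations}
\noindent
Throughout, $\G$ is an infinite, connected, vertex-transitive simple graph of
degree $d$ with a distinguished vertex $o$. Its spectral radius $\rho$ is the
$\ell^2$-norm of the transition operator of simple random walk. Note that
$\rho\ge d^{-1/2}$. We fix $k\ge3$, set $\theta:=d-k+1$ and write $P_p(t)$,
$t\in[0,\infty]$, for the probability that $o$ is occupied at time $t$.

It is convenient to use the parameter $c:=d(1-p)$. For $\ell\in\{k-1,k\}$ consider
two modified processes, in both of which $o$ is initially vacant. In the first, $o$
turns occupied at rate one when it has fewer than $\ell$ vacant neighbors, and
$Y_\ell(c,t)$ is $c$ times the probability that $o$ is vacant at time $t$. In the
second, $o$ is held vacant forever, and $H_\ell(c,t)$ is $c$ times the probability
that $o$ has at least $\ell$ vacant neighbors at time $t$. Thus
\begin{equation}\label{YP}
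Y_k(c,t)=d\bigl(1-P_p(t)\bigr),\qquad\text{while}\qquad y_c(t):=Y_{k-1}(c,t)
\end{equation}
describes a vertex with one extra, permanently vacant neighbor. These functions are
nonincreasing in $t$ and nondecreasing in $c$. For finite $t$ they are jointly
continuous, by the finite speed of propagation.

\begin{lemma}\label{lem-ode}
We have $Y_\ell(c,0)=c$ and $\partial_tY_\ell=H_\ell-Y_\ell$. In particular,
$Y_\ell(c,\infty)=H_\ell(c,\infty)$.
\end{lemma}

\begin{proof}
Couple the two processes so that they agree until $o$ turns occupied in the first.
If $o$ has at least $\ell$ vacant neighbors at time $t$ in the second process, the
same was true earlier, so $o$ is still vacant in the first. Hence $Y_\ell-H_\ell$
is $c$ times the probability that $o$ is vacant and is allowed to flip.
\end{proof}

Let $\psi_\ell(y)$ be the probability that a Poisson($y$) variable is at least
$\ell$, and let $\psi:=\psi_{k-1}$. In the absence of cycles and for large $d$ we
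would have $H_\ell\approx c\psi_\ell(y_c)$ and so $y_c'\approx W_c(y_c)$, where
\begin{equation}
W_c(y):=c\psi(y)-y.
\end{equation}
The next lemma records standard facts; $c_k$ is the constant of~\cite{PSW}.

\begin{lemma}\label{lem-W}
The function $y/\psi(y)$ attains its minimum $c_k$ over $y>0$ at a unique point
$y_k<c_k$. The function $W_{c_k}$ is negative on $[0,\infty)\setminus\{0,y_k\}$,
and $\bar b:=-\frac12c_k\psi''(y_k)>0$. The solution of $\bar y'=W_{c_k}(\bar y)$
with $\bar y(0)=c_k$ obeys $\bar y(t)-y_k\sim1/(\bar bt)$.
\end{lemma}

\begin{proof}
Since $\psi'(y)=e^{-y}y^{k-2}/(k-2)!$, the second derivative is positive on
$(0,k-2)$ and negative on $(k-2,\infty)$. So $y\psi'-\psi$, whose derivative is
$y\psi''$, first increases from $0$ and then decreases to $-1$. Its only positive
zero $y_k$ exceeds $k-2$ and is the unique minimizer. Finally,
$y_k=c_k\psi(y_k)<c_k$, and $W_{c_k}(y)\sim-\bar b(y-y_k)^2$ near $y_k$.
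\end{proof}

Our main result is as follows.

\begin{theorem}\label{thm}
For each $k\ge3$ there is $\rho_k>0$ with the following property. If $\G$ is
transitive with $\rho\le\rho_k$ and $\theta=d-k+1$, then there are $\pt\in(0,1)$,
$0<\qt<q_+\le1$ and $A,B\in(0,\infty)$ such that:
\begin{enumerate}
\item $P_{\pt}(\infty)=\qt$, while $P_p(\infty)\downarrow q_+$ as $p\downarrow\pt$.
The terminal vacant set almost surely has an infinite component if $p\le\pt$, and
almost surely has none if $p>\pt$.
\item $\qt-P_{\pt-h}(\infty)=A\sqrt h+O(h)$ as $h\downarrow0$.
\item $\qt-P_{\pt}(t)\sim B/t$ as $t\to\infty$.
\item For each $q\in(\qt,q_+)$, the first time $t_h(q)$ at which $P_{\pt+h}$
reaches $q$ satisfies
\begin{equation}\label{main}
t_h(q)=\alpha h^{-1/2}+O(1),\quad h\downarrow0,\qquad\text{with }\alpha:=\pi B/A.
\end{equation}
\end{enumerate}
The error terms may depend on $\G$ and $q$. Moreover, $d(1-\pt)\to c_k$ and
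$\alpha\sqrt d\to\pi/\sqrt{\bar b\psi(y_k)}$ as $\rho\to0$.
\end{theorem}

If no finite subgraph of $\G$ has minimal degree at least $k$, then by (1) the graph
becomes fully occupied for all $p>\pt$, and $q_+=1$.

\begin{remark}
Here are three families of examples.

(a) The edges of a finite planar graph can be oriented with out-degrees at most
five. By Cauchy--Schwarz, a planar $\G$ thus has $\rho\le2\sqrt{5/d}$. So the
theorem applies to the hyperbolic lattice in which $d$ faces with $f$ sides meet at
each vertex, for all $f\ge3$, once $d$ is large in terms of $k$. By Euler's formula,
$q_+=1$ if $f\ge6$ or $k\ge6$. This confirms the prediction of a hybrid transition
in~\cite{STBT} for large degrees.

(b) The theorem applies to the Cartesian product of any fixed transitive graph,
such as $\Z^n$, with a regular tree of large degree.

(c) Thom~\cite{T} proved that every finitely generated nonamenable group has finite
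symmetric generating sets with arbitrarily small spectral radius. So every such
group has Cayley graphs to which the theorem applies.
\end{remark}

\begin{remark}
The theorem does not cover a given low-degree lattice such as those simulated
in~\cite{LS}, nor values of $k$ comparable to $d$. On trees the $O(1)$ term in
\eqref{main} has a limit~\cite{BS}. We do not prove this for general $\G$.
\end{remark}

We now state the substitute for the tree recursion. Set $\lambda:=2c_k$; by
monotonicity only $c\in[0,\lambda]$ will matter. Constants $C$, and those implicit
in $O(\cdot)$, depend only on $k$ unless we indicate otherwise. The letter $\eps$
denotes positive quantities that depend only on $k$ and $\rho$ and tend to zero with
$\rho$. Both $C$ and $\eps$ may change from line to line, and $\rho$ is always taken
small enough in terms of $k$. Functions of time are extended to negative times by
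their value at zero. For such a function $f$ and a signed measure $K$ on
$[0,\infty)^j$, put
\[
\|f\|_t:=\sup_{u\ge0}\frac{|f(t-u)|}{1+u},\qquad
K[f](t):=\int\prod_{i=1}^jf(t-u_i)\,K(\dd u).
\]

\begin{proposition}\label{prop}
Let $\ell\in\{k-1,k\}$.
\begin{enumerate}
\item $|H_\ell(c,t)-c\psi_\ell(y_c(t))|\le\eps$ for all $c\in[0,\lambda]$ and
$t\in[0,\infty]$.
\item Let $c_0\in[0,\lambda]$ and $y_*:=y_{c_0}(\infty)$. There are a number
$a_\ell$ and signed measures $K_{\ell,j}$ on $[0,\infty)^j$, $j=1,2,3$, with
\begin{equation}\label{close}
|a_\ell-\psi_\ell(y_*)|+\sum_{j=1}^3\int(1+|u|)^{10}\,
\Bigl|K_{\ell,j}-\frac{c_0}{j!}\psi_\ell^{(j)}(y_*)\delta_0\Bigr|(\dd u)\le\eps,
\end{equation}
such that, for all $c\in[0,\lambda]$ and $t\ge0$,
\begin{multline}\label{expansion}
H_\ell(c,t)=H_\ell(c_0,\infty)+a_\ell(c-c_0)+\sum_{j=1}^3K_{\ell,j}[y_c-y_*](t)\\
+O\bigl(\omega^4+|c-c_0|\,\omega+|c-c_0|^2\bigr).
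\end{multline}
Here $\omega=\omega(t):=\|V\|_t+(1+t)^{-1}$ with
$V:=(y_{c_0}-y_*)+|y_c-y_{c_0}|$.
\end{enumerate}
\end{proposition}

The point is that the error in \eqref{expansion} vanishes to high order at the true
critical state of $\G$, while cycles enter only through the coefficients.
Section~\ref{sec-meta} derives Theorem~\ref{thm} from this. Sections
\ref{sec-brw} and~\ref{sec-exp} prove the proposition.

\section{Proof of the metastable asymptotics}\label{sec-meta}
\noindent
We first locate the transition. Define
\[
\ct:=\inf\{c\in[0,\lambda]\colon y_c(\infty)\ge y_k/2\},\qquad
\yt:=y_{\ct}(\infty),\qquad\pt:=1-\ct/d.
\]

\begin{lemma}\label{lem-loc}
We have $|\ct-c_k|+|\yt-y_k|\le\eps$, and $y_c(\infty)\le\eps$ for all $c<\ct$.
Also, $|y_c(t)-\bar y(t)|\le e^{Ct}(\eps+|c-\ct|)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-ode} and Proposition~\ref{prop}(1),
\begin{equation}\label{rough}
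y_c'=W_c(y_c)+O(\eps),\qquad\text{where }W_c=W_{c_k}+(c-c_k)\psi.
\end{equation}
If $c\ge c_k+C\eps$, the right-hand side is positive when $y_c=y_k$, so the
nonincreasing function $y_c$ never reaches $y_k$. Hence $\ct\le c_k+\eps$. The map
$c\mapsto y_c(\infty)$ is nondecreasing and an infimum of continuous functions, so it
is right continuous and $\yt\ge y_k/2$. Letting $t\to\infty$ gives
$W_c(y_c(\infty))=O(\eps)$ for all $c$. As $W_{c_k}$ is negative except at $0$ and
$y_k$, the first two claims follow. The last one is Gronwall's inequality.
\end{proof}

Apply Proposition~\ref{prop}(2) with $c_0=\ct$ and $\ell=k-1$. Drop the index $\ell$,
let $\kappa$ and $-b$ be the total masses of $K_1$ and $K_2$, and put
\[
\bar K(u):=K_1\bigl((u,\infty)\bigr),\qquad
\gamma:=1+\int_0^\infty\bar K(u)\,\dd u.
\]
By \eqref{close}, $a$ and $b$ are within $\eps$ of the positive numbers $\psi(y_k)$
and $\bar b$, and $\int(1+u)^9|\bar K(u)|\,\dd u\le\eps$.

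For $c=\ct-\eta$ with small $\eta\ge0$, consider
\[
x(t):=\yt-y_c(t),\qquad z(t):=x(t)+\int_0^\infty\bar K(u)\,x(t-u)\,\dd u.
\]
Write $x_0$ for $x$ at $\eta=0$. The function $x$ is nondecreasing, $x\ge x_0$, and
$x_0(t)\uparrow0$. Fubini's theorem gives $\bar K*x'=\kappa x-K_1[x]$. So
Lemma~\ref{lem-ode} and \eqref{expansion} yield
\begin{equation}\label{zeq}
z'=x'+\bar K*x'=(\kappa-1)x+a\eta-K_2[x]+K_3[x]+O(\omega^4+\eta\omega+\eta^2).
\end{equation}
Here $V=x+2|x_0|\ge|x|$, and therefore
\begin{equation}\label{omega}
\|x\|_t\le\omega(t)\le x(t)^++2\|x_0\|_t+(1+t)^{-1}.
\end{equation}

The next lemma shows that the critical state is marginally stable.

\begin{lemma}\label{lem-marg}
We have $\kappa=1$, and $y_{\ct+\eta}(\infty)-\yt=\sqrt{a\eta/b}+O(\eta)$ as
$\eta\downarrow0$.
\end{lemma}

\begin{proof}
Let $f:=y_{\ct+\eta}(\infty)-\yt$, which is nonnegative and tends to zero with $\eta$
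by right continuity. Taking $t\to\infty$ in \eqref{expansion} gives
\[
(\kappa-1)f+a\eta=bf^2+O(f^3+\eta f+\eta^2).
\]
This is impossible for small $\eta>0$ if $\kappa>1$, and it gives the stated
asymptotics if $\kappa=1$.

Suppose that $\kappa<1$, and fix $\delta>0$ much smaller than $1-\kappa$. For
$c=\ct-\eta$ with $\eta>0$, Lemma~\ref{lem-loc} shows that $x$ reaches $\delta/2$ and
$\delta$ at some finite times $t'<t''$. As $x\to x_0\le0$ pointwise, $t'\to\infty$
when $\eta\downarrow0$. So for small $\eta$ we have $\omega\le2\delta$ on $[t',t'']$,
by \eqref{omega}. On this interval \eqref{zeq} gives
$z'\le-(1-\kappa)\delta/2+C\delta^2+C\eta<0$. But $|z-x|\le\eps\delta$ there, so
$z(t'')>z(t')$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-decay}
We have $|x_0(t)|\le C/(1+t)$, and thus $\|x_0\|_t\le C/(1+t)$.
\end{lemma}

\begin{proof}
Take $\eta=0$ and $t\ge1$, and let $n:=|x_0(t/2)|+C/t$, so that $\omega\le n$ on
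$[t,2t]$. On this interval $|z|\le Cn$, and \eqref{zeq} and \eqref{close} give
$z'\ge\bar b\,x_0(2t)^2-C(\eps+n)n^2$. Integrate over $[t,2t]$ and multiply by $t$.
With $U(t):=t|x_0(t)|$ we get
\[
U(2t)^2\le C\bigl(U(t/2)+1\bigr)+C(\eps+n)\bigl(U(t/2)+1\bigr)^2.
\]
By Lemmas \ref{lem-W} and \ref{lem-loc} and the monotonicity of $x_0$, we can make
$\eps+n$ as small as we wish for all $t\ge t_0$, by choosing $t_0$ large and then
$\rho$ small, both in terms of $k$. Then $U(2t)^2\le\frac12U(t/2)^2+C$ for
$t\ge t_0$, and so $U\le C$. The second claim follows from
$1+t\le(1+u)(1+t-u)$ for $0\le u\le t$.
\end{proof}

We can now remove the memory from \eqref{zeq}. Set
\[
\xi(t):=x(t)^++(1+t)^{-1}+\sqrt\eta,\qquad t\ge0.
\]
By \eqref{omega} and Lemma~\ref{lem-decay}, for all $t,u\ge0$,
\begin{equation}\label{xi}
\omega(t)\le C\xi(t),\qquad\xi(t-u)\le(1+u)\xi(t),\qquad
|x(t-u)|\le C(1+u)\xi(t).
\end{equation}

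\begin{lemma}\label{lem-normal}
There is $\beta$ with $|\beta|\le C$, independent of $\eta$, such that for $t>0$,
\begin{gather}
x'=\gamma^{-1}(a\eta+bx^2)+O(\xi^3),\qquad z=\gamma x+O(\xi^2),\label{xeq}\\
z'=a\eta+b\gamma^{-2}z^2+\beta z^3+O(\xi^4+\eta\xi).\label{normal}
\end{gather}
\end{lemma}

\begin{proof}
Let $g$ be a bounded function on the line and $n\in\{2,3\}$. If
$g+\bar K*g=O(\xi^n)$ at positive times and $g=O(1)$ at negative times, then
$g=O(\xi^n)$. Indeed, by \eqref{xi} the finite number
$m:=\sup_{t\le T}|g(t)|/\xi(t)^n$ satisfies $m\le C+\eps m$ for every $T$.

By \eqref{zeq} this applies to $g=x'$ with $n=2$. Hence
\begin{equation}\label{slow}
x(t-u)=x(t)+O\bigl((1+u)^3\xi(t)^2\bigr).
\end{equation}
It follows that $z=\gamma x+O(\xi^2)$ and $K_2[x]=-bx^2+O(\xi^3)$. It also follows
that $g:=x'-\gamma^{-1}(a\eta+bx^2)$ obeys $g+\bar K*g=O(\xi^3)$. This proves
\eqref{xeq}. Integrating the bound on $g$ over $[t-u,t]$ improves \eqref{slow} to
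\[
x(t-u)=x(t)-b\gamma^{-1}u\,x(t)^2+O\bigl((1+u)^5(\eta+\xi(t)^3)\bigr).
\]
Substituting this in the definition of $z$ and in \eqref{zeq}, we find bounded
constants $\beta_1,\beta_2$ with
\[
z=\gamma x+\beta_1x^2+O(\eta+\xi^3),\qquad
z'=a\eta+bx^2+\beta_2x^3+O(\xi^4+\eta\xi).
\]
Up to errors $O(\xi^4+\eta\xi)$, we then have $z^2=\gamma^2x^2+2\gamma\beta_1x^3$ and
$z^3=\gamma^3x^3$. This gives \eqref{normal}.
\end{proof}

\begin{lemma}\label{lem-pass}
We have $x_0(t)\sim-\gamma/(bt)$ as $t\to\infty$. Moreover, there is $\delta_0>0$,
depending only on $k$, such that for each $\delta\in(0,\delta_0]$ the first time
$t(\delta)$ at which $x$ reaches $\delta$ satisfies
\[
t(\delta)=\frac{\pi\gamma}{\sqrt{ab\eta}}+O_\delta(1),\qquad\eta\downarrow0.
\]
\end{lemma}

\begin{proof}
We first show that $x$ does not approach zero too early. Let $b':=b/\gamma$, and
let $\iota\in(0,1)$ be small and $t_1$ large, both in terms of $k$. By Lemmas
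\ref{lem-W} and~\ref{lem-loc}, the inequality
\begin{equation}\label{barrier}
x(t)<-\frac1{2b't}
\end{equation}
holds at $t=t_1$ once $\rho$ and $\eta$ are small. It persists while
$t\le\iota\eta^{-1/2}$. Indeed, at a first time of equality we would have
$x'\ge1/(2b't^2)$ and $\xi\le2/t$, whereas \eqref{xeq} gives
\[
x'\le\bigl(1/(4b')+C\iota^2+C/t_1\bigr)t^{-2}.
\]
Consequently,
\begin{equation}\label{comp}
C^{-1}\xi\le|x|+\sqrt\eta\le C\xi\qquad\text{for }t\ge t_1,
\end{equation}
with $C$ independent of $t_1$. For $\eta=0$, \eqref{xeq} and \eqref{barrier} yield
$(-1/x_0)'=b'+O(1/t)$, which proves the first claim.

Now choose $\delta_0$ small and $t_1\ge1/\delta_0$. For small $\eta>0$ we have
$\xi\le3\delta_0$ on $I:=[t_1,t(\delta)]$. By \eqref{xeq} and \eqref{comp}, on this
interval $x'\ge\xi^2/C$, the quantity $|z|+\sqrt\eta$ is comparable to $\xi$, and
$|\beta z|\le\frac12b\gamma^{-2}$. Let $D(w):=a\eta+b\gamma^{-2}w^2$. Then
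\eqref{normal} gives
\[
\frac{z'}{D(z)+\beta z^3}=1+O(\xi^2+\eta/\xi)\qquad\text{on }I.
\]
The error has a bounded integral, because
\[
\int_I(\xi^2+\eta/\xi)\,\dd t\le C\int_I(1+\eta\xi^{-3})\,x'\,\dd t
\le C\int_{-\lambda}^{\lambda}\Bigl(1+\frac\eta{(|w|+\sqrt\eta)^3}\Bigr)\dd w\le C.
\]
Thus $t(\delta)$ equals, up to $O(1)$, the integral of $1/(D(w)+\beta w^3)$ from
$z(t_1)<0$ to $z(t(\delta))>0$. Both endpoints stay away from zero as
$\eta\downarrow0$. Write the integrand as $1/D-\beta w^3/D^2+O(w^6/D^3)$. The first
term contributes $\pi\gamma/\sqrt{ab\eta}+O_\delta(1)$. The second is odd, and
bounded away from the origin uniformly in $\eta$. The third is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Put $\qt:=P_{\pt}(\infty)$ and $q_+:=\lim_{p\downarrow\pt}P_p(\infty)$. By
Proposition~\ref{prop}(1) and Lemma~\ref{lem-loc},
$Y_k(\ct,\infty)=c_k\psi_k(y_k)+O(\eps)$, whereas $Y_k(c,\infty)\le\eps$ for $c<\ct$.
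So $\qt<q_+$.

Suppose that all terminal vacant components at $\pt$ were finite. In the standard
monotone coupling, the component of $o$ would then stay vacant for $p$ slightly
above $\pt$, forcing $q_+=\qt$. By ergodicity and monotonicity, there is thus almost
surely an infinite component for $p\le\pt$. Lemma~\ref{lem-finite} below shows that
there is none for $p>\pt$. This proves (1).

Next apply Proposition~\ref{prop}(2) with $c_0=\ct$ and $\ell=k$. The total mass
$\kappa'$ of $K_{k,1}$ is within $\eps$ of $c_k\psi_k'(y_k)>0$. By
Lemma~\ref{lem-marg},
\[
Y_k(\ct+\eta,\infty)=Y_k(\ct,\infty)+\kappa'\sqrt{a\eta/b}+O(\eta).
\]
For $c=\ct-\eta$, \eqref{xi} and \eqref{slow} give
$H_k(c,t)=Y_k(\ct,\infty)-\kappa'x(t)+O(\xi^2)$. Since
$Y_k(c,t)=ce^{-t}+\int_0^te^{-u}H_k(c,t-u)\,\dd u$, we also have
\begin{equation}\label{Yk}
Y_k(c,t)=Y_k(\ct,\infty)-\kappa'x(t)+O(\xi^2).
\end{equation}
Recall \eqref{YP} and note that $\eta=dh$. We obtain (2) and (3), and
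Lemma~\ref{lem-pass} becomes $t(\delta)=\alpha h^{-1/2}+O_\delta(1)$, with
\[
A=\kappa'\sqrt{\frac a{bd}},\qquad B=\frac{\kappa'\gamma}{bd},\qquad
\alpha=\frac{\pi\gamma}{\sqrt{abd}}=\frac{\pi B}A.
\]
The limits as $\rho\to0$ follow from Lemma~\ref{lem-loc} and \eqref{close}.

It remains to compare $t_h(q)$ with $t(\delta)$. If $\delta$ is small in terms of
$q-\qt$, then \eqref{Yk} shows that $t_h(q)\ge t(\delta)$ for small $h$. For the
upper bound, let $\delta_1>0$ be small in terms of $k$. The function $W_{c_k}$ is
negative on $[\delta_1,y_k-\delta_0/2]$. So by \eqref{rough}, $y_c$ falls below
$\delta_1$ by a time $t_*\le t(\delta_0)+C$, once $\rho$ and $\eta$ are small.

Now use Proposition~\ref{prop}(2) with $c_0=c$, for which $V=f:=y_c-y_c(\infty)$. As
$y_c(\infty)\le\eps$ and $\psi'(0)=0$, we get $f'\le-f+(\eps+C\omega)\omega$. If
$t'\ge t_*$ and $t\ge t'+r$, then $\omega(t)\le f(t')+C/r$. So for $\delta_1$ small
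and $r$ large,
\[
f'(t)\le-f(t)+\tfrac12f(t')+C/r,\qquad t\ge t'+r.
\]
Hence $f(t'+2r)\le\frac12f(t')+C/r$, and $f(t_*+2nr)\le2^{-n}+C/r$ for all $n$. Thus
$\omega(t_*+u)\to0$ as $u\to\infty$, uniformly in small $\eta>0$. By
\eqref{expansion} with $\ell=k$ and Lemma~\ref{lem-ode}, the same holds for
$Y_k(c,t_*+u)-Y_k(c,\infty)$. Since $P_{\pt+h}(\infty)\ge q_+>q$, we conclude that
$t_h(q)-t_*$ is bounded above. This proves (4).
\end{proof}

\section{Branching representation}\label{sec-brw}
\noindent
We generate the initial configuration in two steps. A vertex is \emph{open} with
probability $\lambda/d$, an open vertex is vacant with probability $s:=c/\lambda$,
and all other vertices are occupied. Only the open cluster of $o$ matters. We obtain
it, in the usual way, by pruning a branching random walk.

Let $\W$ be the set of finite nearest-neighbor walks from $o$, viewed as a $d$-ary
tree with root $\rt$. Its elements are called \emph{nodes}. A node $u$ has length
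$|u|$, endpoint $\bar u\in\G$ and parent $u^-$. Write $\W_u$ for the set consisting of
$u$ and its descendants. Write $[u]$ for the set consisting of $u$ and its ancestors,
with the root excluded. Fix a total order $\prec$ in which shorter walks come first.
Declare the nodes other than $\rt$ open independently with probability $\lambda/d$,
and set
\[
\TT_w:=\{u\in\W_w\colon\text{all nodes of }[u]\setminus[w]\text{ are open}\},
\qquad\TT:=\TT_\rt.
\]

Two nodes \emph{clash} if their distance in the tree is at least two and their
endpoints are equal or adjacent in $\G$. Let $R$ be the set of clashing pairs in
$\TT$. Given $R'\subset R$, define a graph $\Gamma(R')$ as follows. Keep the root. Go
through the other nodes of $\TT$ in the order $\prec$, and keep $u$ if $u^-$ is kept
and no kept $v\prec u^-$ has $\{u,v\}\in R'$. Join two kept nodes if they are parent
and child or form a pair in $R'$. The same construction applied to $\TT_w$, with root
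$w$ and all clashing pairs in $\TT_w$, gives a graph $\Gamma_w$.

A pair \emph{covers} $w\ne\rt$ if exactly one of its nodes lies in $\W_w$. We call $w$
\emph{covered} if some pair in $R$ covers it. To \emph{cut} $w$ is to delete from $R'$
all pairs that cover $w$. We only use sets $R'$ obtained from $R$ by finitely many
cuts.

\begin{lemma}\label{lem-cluster}
The graph $\Gamma_w$ has the law of the open cluster of $\bar w$, given that $\bar w$
is open. If $w$ is kept in $\Gamma(R')$ and no pair in $R'$ covers $w$, then the part
of $\Gamma(R')$ in $\TT_w$ results from applying the construction to $\TT_w$ alone.
It is joined to the rest only by the edge $\{w^-,w\}$, and the rest does not depend
on $\TT_w$.
\end{lemma}

\begin{proof}
For the first claim it suffices to take $w=\rt$. Process the kept nodes in order. At
a node $v$, test each neighbor of $\bar v$ that is neither $o$ nor already tested,
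and declare it open if the corresponding child $u$ of $v$ is open. Each test uses a
fresh Bernoulli variable. The vertex $\bar u$ is $o$ or was tested before exactly
when it is equal or adjacent to $\bar v'$ for some kept $v'\prec v$, that is, when $u$
clashes with such a $v'$. So the kept nodes correspond to $o$ and the vertices that
test open. Two of them have adjacent endpoints exactly when they are parent and
child or clash. The second claim is immediate from the construction.
\end{proof}

The same exploration shows that each $\Gamma(R')$ consists of finitely many copies of
subgraphs of $\G$, joined by single edges. So its degrees are bounded.

Next we put a dynamics on these graphs, in which ``living'' stands for vacant. Each
node has an independent rate-one Poisson clock on the whole real line, and one of
three \emph{types}: seed, early or ordinary. At time $-\infty$ all seeds die. Then,
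still at time $-\infty$, early nodes with fewer than $k$ living neighbors die in
successive stages until none is left. Afterwards, a node dies at the first ring of
its clock at which it has fewer than $k$ living neighbors, except that ordinary
nodes ignore the rings before time zero. Changing a type from seed to early, or from
early to ordinary, can only delay deaths. Almost surely, every death is forced by
finitely many earlier ones, since no infinite self-avoiding path carries a
decreasing sequence of rings in a bounded time interval.

Let $\tau_w\in[-\infty,\infty]$ be the death time of $w$ in $\Gamma_w$ when the
threshold at $w$ is lowered to $k-1$. Fix $t\ge0$ and $\ell\in\{k-1,k\}$. Let
$F=F(R')$ be the indicator that the root is not a seed and that, when it is held
alive forever, it has at least $\ell$ living neighbors in $\Gamma(R')$ at time $t$.
Expectations are always taken at $R'=R$.

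In the \emph{ordinary model}, the nodes are independently seeds with probability
$1-s$ and ordinary otherwise. By Lemma~\ref{lem-cluster} and transitivity,
\begin{equation}\label{ident}
\lambda\,\PP(\tau_w>r)=y_c(r)\quad\text{for all real }r,\qquad
\lambda\,\E F=H_\ell(c,t).
\end{equation}
The \emph{early model} has early nodes in place of the ordinary ones. It is invariant
under time shifts, and \eqref{ident} holds for it with $y_c(\infty)$ and
$H_\ell(c,\infty)$ on the right.

Let $\cut_w$ be the operator on functions of $R'$ that cuts $w$. These operators
commute. For $r\in[-\infty,\infty]$, define $F^{w\to r}$ by cutting $w$, replacing
$\TT_w$ by a single leaf $w$ that dies at time $r$, evaluating $F$ and multiplying by
$\1_{\{w\in\TT\}}$. We then call $w$ an \emph{input}. Several inputs are allowed if
none is an ancestor of another. Once $w$ is cut, $\TT_w$ evolves as in the definition
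of $\tau_w$ until $w^-$ dies, and it is irrelevant to the other nodes afterwards.
Hence
\begin{equation}\label{bridge}
\1_{\{w\in\TT\}}\,\cut_wF=F^{w\to\tau_w},
\end{equation}
provided no strict descendant of $w$ is cut. Moreover, $\tau_w$ is independent of all
the variables that enter $F^{w\to r}$.

The spectral radius enters through the following estimate.

\begin{lemma}\label{lem-cover}
For $n\ge1$ and $j>0$, the expected number of $v\in\TT$ with $|v|=n$ and at least $j$
covered nodes in $[v]$ is at most $(16\lambda)^n\rho^{j/4}$.
\end{lemma}

\begin{proof}
Let $p_N$ be the $N$-step return probability of simple random walk. One step from
$o$ produces a distribution of $\ell^2$-norm $d^{-1/2}$, so $p_N\le\rho^{N-2}/d$ for
$N\ge2$. The probability that the walk is within distance one of its starting point
after $N\ge2$ steps is therefore
\begin{equation}\label{return}
p_N+d\,p_{N+1}\le\rho^N+\rho^{N-1}\le2\rho^{N/2}.
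\end{equation}

Let $\rt=v_0,\dots,v_n=v$ be the path to $v$. The $i$-th \emph{rib} consists of the
nodes of $\TT$ whose last ancestor on this path is $v_i$, including $v_i$ itself. Call
$(i,i']$ a \emph{link} if a node of rib $i$ clashes with a node of rib $i'$. The
covered nodes of $[v]$ are those whose index lies in a link. Take a minimal family of
links with the same union as all links, ordered by left endpoints. By minimality, the
closures of two links whose ranks differ by at least two are disjoint. So there is a
family of links with disjoint closures and total length at least $j/2$. There are at
most $2^n$ possible families of this kind, each with at most $n$ members.

Fix one such family and count $v$ together with a clashing pair for each link. The
paths leading to these pairs lie in distinct ribs. So each step of these paths, and
of the path to $v$, contributes a factor $\lambda$ times a random-walk transition
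probability. By the symmetry of the walk, the Markov property and \eqref{return}, the
expected count is at most $\lambda^n$ times the product over the links of
\[
\sum_{l,l'\ge0}\lambda^{l+l'}\,2\rho^{(l+l'+i'-i)/2}\le8\rho^{(i'-i)/2}.
\]
Here we used $\lambda\sqrt\rho\le1/2$. The claim follows.
\end{proof}

The \emph{block} $\BB$ consists of the root and all $u\in\TT$ for which every node of
$[u]$ is covered. Let $M:=\max_{u\in\BB}|u|$. Moving backward from $t$, divide time
into consecutive \emph{rounds}, each of which ends as soon as every clock in $\BB$ has
rung during it. Let $t-L$ be the end of round number $|\BB|$. Let $\ZZ$ consist of $t$
and all rings in $[t-L,t]$ of the clocks in $\BB$. Finally, set
\[
\Xi:=2^{M+1}\,\bigl|\{u\in\TT\colon|u|\le M+1\}\bigr|\,|\ZZ|\,(1+L).
\]
None of these objects depends on the types.

\begin{lemma}\label{lem-moment}
We have $\E\,\Xi^{20}\le C$ and $\E(\Xi^{20};\,\BB\ne\{\rt\})\le\eps$.
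\end{lemma}

\begin{proof}
Lemma~\ref{lem-cover} gives $\PP(M\ge n)\le(16\lambda\rho^{1/4})^n$. Given $\TT$, the
length of a round is a maximum of $|\BB|$ exponentials, and the number of rings in it
is a coupon-collector variable. So each conditional moment of $|\ZZ|(1+L)$ is bounded
by a polynomial in $|\BB|$. Each fixed moment of the size of the first $n+1$
generations of $\TT$ is at most $C^{n+1}$, uniformly in $d$, by Minkowski's
inequality. Cauchy--Schwarz now gives
$\E(\Xi^{20};M=n)\le C^{n+1}(16\lambda\rho^{1/4})^{n/2}$. Sum over $n\ge0$ or $n\ge1$.
\end{proof}

The next lemma says that the block forgets what happened before time $t-L$.

\begin{lemma}\label{lem-memory}
Almost surely, the following holds for all types, all finite sets of cuts and all
sets of inputs with parents in $\BB$.
\begin{enumerate}
\item $F$ depends on the time $r$ prescribed at an input only through the indicators
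$\1_{\{r>\zeta\}}$, $\zeta\in\ZZ$.
\item If $L<t$, then $F$ is unchanged when the type of a node of $\BB$ is switched
between early and ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
The state of an input matters only at time $t$ and at the rings of its parent up to
time $t$. For (1) it thus suffices to compare two input times that are both at most
$t-L$. In either part we then have a fast and a slow evolution whose data differ at
one node $v$. Call a node \emph{late} if its death time is larger in the slow
evolution.

Let $u\ne v$ be late. When $u$ dies in the fast evolution, it still has at least $k$
living neighbors in the slow one. At least $k$ of these live, in the slow evolution,
up to the time at which their number drops below $k$. One of them, $u'$, died before
$u$ in the fast evolution. So $u'$ is late, and in the slow evolution $u$ dies no
later than at its first ring following the death of $u'$. (If $u$ is ordinary, these
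slow death times are positive, so that ring is not ignored.) In part (2) the same
reasoning applies to $u=v$, unless $v$ dies in the slow evolution at its first ring
after time zero.

Suppose that $F$ differs in the two evolutions. Then the root has a late neighbor
that is alive at time $t$ in the slow evolution. Iterating the step $u\mapsto u'$
gives a chain of late nodes that die earlier and earlier in the fast evolution. The
chain is self-avoiding and finite, so it stops at $v$. By Lemma~\ref{lem-cluster}, a
self-avoiding path from the root to $v$ stays in $\BB\cup\{v\}$. In the slow evolution
$v$ dies by time $t-L$ in part (1), and before the earliest round is over in part
(2). Each of the other $|\BB|-1$ rounds then kills at least one more node of the
chain, until none is left. So the whole chain is dead at time $t$, a contradiction.
\end{proof}

We can also supply the missing piece of Theorem~\ref{thm}(1). It relies only on
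Lemma~\ref{lem-loc} and the estimates above.

\begin{lemma}\label{lem-finite}
If $c<\ct$, all components of the terminal vacant set are almost surely finite.
\end{lemma}

\begin{proof}
Consider the ordinary model on $\Gamma(R)$, with threshold $k$ at the root as well.
If the root lies in an infinite component of nodes that never die, there is a ray
$(v_i)$ in $\TT$ such that this component meets every $\TT_{v_i}$. Call the rib
$U_i:=\TT_{v_i}\setminus\TT_{v_{i+1}}$ \emph{bad} if some child $u\in U_i$ of $v_i$
has $\tau_u=\infty$ or is covered by a pair contained in $U_i$.

Suppose that $i\ge1$, that neither $v_i$ nor $v_{i+1}$ is covered, and that $U_i$ is
not bad. Then $v_i$ belongs to the component and none of its children is covered. Its
only possible neighbors in the component are thus $v_{i-1}$ and $v_{i+1}$,
contradicting $k\ge3$. So for each $n$, either at least $n/4$ nodes of $[v_{n+1}]$ are
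covered, or at least $n/2$ of $U_1,\dots,U_n$ are bad.

For a fixed node $v_{n+1}$ conditioned to lie in $\TT$, these ribs are independent.
Each is bad with probability at most $y_c(\infty)+\PP(\BB\ne\{\rt\})\le\eps$. By
Lemma~\ref{lem-cover}, the probability of an infinite component at the root is at most
$(16\lambda)^{n+1}\rho^{n/16}+\lambda^{n+1}2^n\eps^{n/2}$, which tends to zero.
\end{proof}

\section{Proof of the expansion}\label{sec-exp}
\noindent
For a finite set $S$ of nodes other than the root, put
$\QQ_S:=\prod_{v\in S}(1-\cut_v)$. Cutting a node that is not covered has no effect.
So if $S$ contains $[v]$ for each $v\in S$, in which case we call it \emph{closed},
then
\begin{equation}\label{vanish}
\QQ_Sf=0\quad\text{at }R'=R\text{ unless }S\subset\BB.
\end{equation}

Suppose that the types are independent, with laws that depend differentiably on a
parameter $\sigma$ at finitely many nodes and are fixed elsewhere. Let $\partial_v$ be
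the operator that integrates the type of $v$ against the $\sigma$-derivative of its
law. The key identity expresses a derivative through the derivative of the law of
$\tau_w$, with coefficients supported on the block.

\begin{lemma}\label{lem-diff}
Let $S$ be finite and closed. Let $f$ be obtained from $F$ by introducing a finite set
$J$ of inputs, which lie outside $S$ and have parents in $S\cup\{\rt\}$, and possibly
by prescribing the type of a node of $S\cup\{\rt\}$. Then
\begin{equation}\label{diff}
\frac{\dd}{\dd\sigma}\E^\sigma(\QQ_Sf)
=\sum_w\int\E^\sigma\bigl(\QQ_{S\cup[w^-]}f^{w\to r}\bigr)\,
\partial_\sigma\PP^\sigma(\tau_w\in\dd r)
+\sum_v\E^\sigma\bigl(\QQ_{S\cup[v]}\,\partial_vf\bigr).
\end{equation}
Both sums exclude the inputs and their descendants, and the first also excludes
$S\cup\{\rt\}$.
\end{lemma}

\begin{proof}
By the product rule, the left-hand side is $\sum_v\E^\sigma(\QQ_S\partial_vf)$. Let
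$v_1,\dots,v_n$ be the nodes of $[v]\setminus S$, listed from the top, and insert the
identity
\[
1=\sum_{i=1}^n(1-\cut_{v_1})\cdots(1-\cut_{v_{i-1}})\,\cut_{v_i}
+\prod_{i=1}^n(1-\cut_{v_i}).
\]
The last product gives the second sum in \eqref{diff}. The other terms with a given
$v_i=w$ add up to $\sum_{v\in\W_w}\E^\sigma(\QQ_{S\cup[w^-]}\cut_w\partial_vf)$. This
is the derivative of $\E^\sigma(\QQ_{S\cup[w^-]}\cut_wf)$ with respect to the laws of
the types in $\W_w$ alone. These types are irrelevant if $w\notin\TT$. Otherwise, by
\eqref{bridge}, they enter only through the independent variable $\tau_w$. This gives
the first sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}(1)]
Let $F^\circ$ be $F$ with all children of the root cut. Then $F=F^\circ$ when
$\BB=\{\rt\}$, an event of probability at least $1-\eps$. By \eqref{bridge} and
\eqref{ident}, $\lambda\,\E F^\circ$ is $c$ times the probability that a
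Binomial($d,y_c(t)/d$) variable is at least $\ell$. Since $d\ge\rho^{-2}$, Poisson
approximation completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}(2)]
Let $s_0:=c_0/\lambda$ and $s:=c/\lambda$. We interpolate between the early model with
parameter $s_0$ and the ordinary model with parameter $s$, and apply Taylor's formula.

\smallskip\noindent\emph{Step 1: The interpolation.}
Fix $n$. Nodes of length greater than $n$ are seeds with probability $1-s_0$ and
ordinary otherwise. The types of the remaining nodes depend on $\sigma\in[0,2]$. For
$\sigma\le1$ they are seed, early or ordinary with respective probabilities $1-s_0$,
$(1-\sigma)s_0$ and $\sigma s_0$. For $\sigma\ge1$ they are ordinary with probability
$s_0+(\sigma-1)(s-s_0)$ and seeds otherwise.

Put $m^\sigma(w,r):=\PP^\sigma(\tau_w>r)$ and $g_\sigma:=m^2-m^\sigma$. The map
$\sigma\mapsto m^\sigma(w,r)$ is monotone on $[0,1]$ and on $[1,2]$. By comparison with
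the models in which all nodes are changed, and since $\lambda>1$,
\begin{equation}\label{variation}
|g_\sigma(w,r)|\le\int_0^2|\partial_{\sigma'}m^{\sigma'}(w,r)|\,\dd\sigma'\le V(r).
\end{equation}

\smallskip\noindent\emph{Step 2: Multilinear forms.}
Consider functions of the form $g(w,r)=\pi_w((r,\infty])$, where the $\pi_w$ are signed
measures on $[-\infty,\infty]$ of total mass zero that vanish for $|w|>n$. Both
$g_\sigma$ and $\partial_\sigma m^\sigma$ are of this form. Set
$\KK_0^\sigma:=\E^\sigma F$ and
\[
\KK_j^\sigma[g_1,\dots,g_j]:=\sum_{w_1,\dots,w_j}\int
\E^\sigma\bigl(\QQ_SF^{w_1\to r_1,\dots,w_j\to r_j}\bigr)
\prod_{i=1}^j\pi_{i,w_i}(\dd r_i).
\]
The sum is over distinct nodes other than the root, none an ancestor of another, and
$S:=\bigcup_i[w_i^-]$. The form $\KK_j^\sigma$ is symmetric. Define $\EE_j^\sigma$ in
the same way, with $\QQ_S$ replaced by $\sum_v\QQ_{S\cup[v]}\partial_v$. For fixed
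arguments, Lemma~\ref{lem-diff} says that
\[
\frac{\dd}{\dd\sigma}\KK_j^\sigma[g_1,\dots,g_j]
=\KK_{j+1}^\sigma[g_1,\dots,g_j,\partial_\sigma m^\sigma]
+\EE_j^\sigma[g_1,\dots,g_j].
\]
Differentiate $\sum_{j=0}^3\KK_j^\sigma[g_\sigma^{\otimes j}]/j!$ in $\sigma$. The sum
telescopes, and since $g_2=0$ we obtain
\begin{equation}\label{taylor}
\KK_0^2=\sum_{j=0}^3\frac{\KK_j^0[g_0^{\otimes j}]}{j!}
+\int_0^2\Bigl(\frac{\KK_4^\sigma[g_\sigma^{\otimes3},\partial_\sigma m^\sigma]}{3!}
+\sum_{j=0}^3\frac{\EE_j^\sigma[g_\sigma^{\otimes j}]}{j!}\Bigr)\dd\sigma.
\end{equation}

\smallskip\noindent\emph{Step 3: The remainder.}
By \eqref{vanish}, only terms with $S\subset\BB$ contribute. For these,
$|w_i|\le M+1$ and $|S|\le jM$. By Lemma~\ref{lem-memory}(1), the function
$\Phi(r):=\QQ_SF^{w_1\to r_1,\dots,w_j\to r_j}$ is a step function of each $r_i$ with
jumps in $\ZZ$. Summation by parts gives
\begin{equation}\label{parts}
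\int\Phi(r)\prod_{i=1}^j\pi_{i,w_i}(\dd r_i)
=\sum_{\zeta\in\ZZ^j}\Delta\Phi(\zeta)\prod_{i=1}^jg_i(w_i,\zeta_i),
\end{equation}
where the mixed increment $\Delta\Phi(\zeta)$ is at most $2^{j(M+1)}$ in absolute value.
Thus
\[
\bigl|\KK_j^\sigma[g_1,\dots,g_j]\bigr|\le\E\prod_{i=1}^j\Lambda(g_i),\qquad
\Lambda(g):=2^{M+1}\sum_{w\in\TT,\,|w|\le M+1}\ \sum_{\zeta\in\ZZ}|g(w,\zeta)|.
\]
The law of $\Lambda$ does not depend on $\sigma$, and $\Lambda(V)\le\Xi\,\|V\|_t$. By
\eqref{variation} and Lemma~\ref{lem-moment}, the $\KK_4$ term in \eqref{taylor} is
$O(\omega^4)$.

In $\EE_j^\sigma$, only $v\in\BB$ contribute. The sum over $v$ and the additional cuts
cost at most a factor $\Xi$. For $\sigma<1$, the operator $\partial_v$ compares the
early and ordinary types, so by Lemma~\ref{lem-memory}(2) it gives zero unless $L\ge t$.
The contribution of $[0,1]$ to the $\EE$ terms is therefore at most
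\[
C\,\E(\Xi^4;L\ge t)\le C(1+t)^{-4}\le C\omega^4.
\]
For $\sigma>1$, the operator $\partial_v$ carries a factor $s-s_0$. So the terms with
$j\ge1$ contribute $O(|c-c_0|\,\omega)$. The term with $j=0$ is $(s-s_0)D^\sigma$, where
we define, for all $\sigma\in[0,2]$,
\[
D^\sigma:=\sum_{|v|\le n}\E^\sigma\bigl(\QQ_{[v]}
(F^{v\text{ ordinary}}-F^{v\text{ seed}})\bigr).
\]
Lemma~\ref{lem-diff} applies to each term of $D^\sigma$. Bounding the two sums in
\eqref{diff} as above gives
\[
|D^\sigma-D^0|\le C\,\E\bigl(\Xi\Lambda(V)\bigr)+C\,\E(\Xi^2;L\ge t)+C|s-s_0|\,\E\,\Xi^2
\le C(\omega+|c-c_0|).
\]
Altogether, uniformly in $n$,
\begin{equation}\label{finite-n}
\KK_0^2=\sum_{j=0}^3\frac{\KK_j^0[g_0^{\otimes j}]}{j!}+(s-s_0)D^0
+O\bigl(\omega^4+|c-c_0|\,\omega+|c-c_0|^2\bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: The limit $n\to\infty$.}
By the finite speed of propagation, $\lambda\KK_0^2\to H_\ell(c,t)$ and
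$\lambda m^2(w,r)\to y_c(r)$. At $\sigma=0$, each death time, with any given cuts and
inputs, eventually equals its value in the early model with parameter $s_0$. This is
because each death in that model is forced by finitely many others. Hence
$\lambda\KK_0^0\to H_\ell(c_0,\infty)$ and $\lambda g_0(w,r)\to y_c(r)-y_*$. With
expectations now taken in the early model, define
\begin{align*}
K_{\ell,j}&:=\frac{\lambda^{1-j}}{j!}\sum_{w_1,\dots,w_j}
\E\sum_{\zeta\in\ZZ^j}\Delta\Phi(\zeta)\,\delta_{(t-\zeta_1,\dots,t-\zeta_j)},\\
a_\ell&:=\sum_v\E\bigl(\QQ_{[v]}(F^{v\text{ early}}-F^{v\text{ seed}})\bigr).
\end{align*}
By shift invariance, neither depends on $t$. Dominated convergence in \eqref{parts}
gives $\lambda\KK_j^0[g_0^{\otimes j}]/j!\to K_{\ell,j}[y_c-y_*](t)$. Similarly, by
Lemma~\ref{lem-memory}(2), $D^0$ tends to $a_\ell+O((1+t)^{-4})$. Multiplying
\eqref{finite-n} by $\lambda$, we obtain \eqref{expansion}.

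\smallskip\noindent\emph{Step 5: The coefficients.}
On the event $\BB=\{\rt\}$, only children $w_i$ of the root contribute to $K_{\ell,j}$,
and $F$ may be replaced by $F^\circ$. The contribution of the complementary event to the
weighted norm in \eqref{close} is at most $C\,\E(\Xi^{13};\BB\ne\{\rt\})\le\eps$, both
for $F$ and for $F^\circ$. The function $F^\circ$ depends on an input at a child of the
root only through $\1_{\{r>t\}}$. So the measure it produces is
\[
\frac{c_0}{j!}\,\frac{d(d-1)\cdots(d-j+1)}{d^j}\,
\E\bigl(\nabla^j\1_{\{\cdot\,\ge\ell\}}(X)\bigr)\,\delta_0,
\]
where $\nabla$ is the forward difference and $X$ is Binomial($d-j,y_*/d$). By Poisson
approximation, the coefficient of $\delta_0$ is within $\eps$ of
$c_0\psi_\ell^{(j)}(y_*)/j!$. Likewise, the term $v=\rt$ in $a_\ell$ is
$\psi_\ell(y_*)+O(\eps)$, and the other terms add up to at most
$\E(\Xi;\BB\ne\{\rt\})\le\eps$. This proves \eqref{close}.
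\end{proof}

\end{document}
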